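\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathfrak{V}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[On the Donoho--Stark problem in the plane]{On the Donoho--Stark problem in the plane and sharp operator recovery from incomplete information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Faber--Krahn inequality for band-limited functions of two variables. If the spectrum lies in a disk, then among all sets of a given area the largest $L^p$ concentration is reached by disks, and only by disks, for every $1\le p<\infty$. For $p=2$ this is the planar form of a conjecture of Donoho and Stark. For $p=1$ it determines the exact range of Logan's phenomenon in the plane: with bandwidth $W$, $L^1$-minimization corrects arbitrary errors on every set of area less than $\pi/(4W^2)$, and this number cannot be increased. Applied on phase space, the result gives the sharp threshold for recovering a band-limited operator from its corrupted Husimi function. It also gives a concentration inequality for the operator short-time Fourier transform that is sharp in the limit of small bandwidth. The proof reduces the problem to a free boundary problem on the line, whose minimizers are shown to be symmetric.
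\end{abstract}

\subjclass[2020]{42B10, 30D15, 49Q10, 81S30, 94A12}
\keywords{Donoho--Stark conjecture, Faber--Krahn inequality, Logan's phenomenon, band-limited operators, concentration estimates}

\maketitle

\section{Introduction}

A band-limited signal that has been corrupted on a small set can be restored exactly by $L^1$-minimization, however large the errors are. This is Logan's phenomenon \cite{Logan,DS89,DL}. It occurs whenever every band-limited function has less than half of its $L^1$ norm on the corrupted set. Deciding how much information may be lost therefore amounts to solving a concentration problem.

Abreu, Speckbacher and Svela \cite{ASS} extended this principle to phase space representations of operators. Their quantum large sieve inequalities give sufficient conditions for recovery. The sharp bound in their work concerns the rank-one Gaussian window. It rests on the Faber--Krahn inequality of Nicola and Tilli \cite{NT}, whose proof uses the Fock space of entire functions, a structure that general windows of higher rank do not provide.

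We determine the sharp bounds for operators with compactly supported spreading function. These are the band-limited operators of communication theory \cite{PW}. Their phase space representations are band-limited functions of \emph{two} variables. The question thus becomes a classical one: which planar set of given area can hold the largest part of a band-limited function? We show that the answer is the disk.

Let $K\subset\R^2$ be compact and convex with nonempty interior. Let $PW^p_K$ be the space of $u\in L^p(\R^2)$ whose Fourier transform is supported in $K$. For $0\neq u\in PW^p_K$ and measurable $\Omega\subset\R^2$, put
\[
\Phi^{(p)}_\Omega(u)=\frac{\int_\Omega|u|^p\,dz}{\int_{\R^2}|u|^p\,dz}.
\]
If $w_K(\theta)$ is the width of $K$ in the direction $(\cos\theta,\sin\theta)$, we call
\[
N_K=\int_0^\pi\frac{d\theta}{w_K(\theta)^2}
\]
the \emph{Nyquist area} of $K$. It is the area of the polar body of $K-K$, and equals $\pi/(4W^2)$ for a disk of radius $W$. Finally, for $s>0$ let
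\[
\Lambda_p(s)=\sup_{0\neq u\in PW^p_D}\Phi^{(p)}_{D'}(u),\qquad\text{where $D,D'$ are disks with } |D'|=sN_D .
\]
By scaling, this depends only on $p$ and $s$. The number $\Lambda_2(s)$ is the largest eigenvalue in Slepian's concentration problem for the disk \cite{Slepian}, with parameter $c=\pi\sqrt s$.

The results for functions are stated in Section~\ref{ss:functions} and those for operators in Section~\ref{ss:operators}. Section~\ref{s:prel} collects background material. Section~\ref{s:line}, the main part of the paper, solves a variational problem on the line. The planar inequality is deduced in Section~\ref{s:plane}. Sections~\ref{s:stft} and \ref{s:recovery} treat the operator short-time Fourier transform (STFT) and recovery.

\subsection{A Faber--Krahn inequality for band-limited functions}\label{ss:functions}

In 1989, Donoho and Stark \cite{DS89} conjectured that intervals maximize the energy concentration of functions on $\R$ with spectrum in an interval. They proved this for small time-bandwidth products by rearrangement \cite{DS93}. The conjecture on the line was recently settled by Abreu and Speckbacher \cite{AS26}, and its stability is studied in \cite{Zelent}. In several variables there are large sieve bounds \cite{HL}, but to our knowledge the optimal sets of a general prescribed measure have not been identified in any dimension greater than one.

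\begin{theorem}\label{thm:FK}
Let $1\le p<\infty$ and $0<|\Omega|<\infty$. For every nonzero $u\in PW^p_K$,
\begin{equation}\label{eq:FK}
\Phi^{(p)}_\Omega(u)\le\Lambda_p\big(|\Omega|/N_K\big).
\end{equation}
If $K$ is a disk, then equality holds for some $u$ if and only if $\Omega$ is a disk, up to a null set. The function $\Lambda_p$ is strictly increasing and takes values in $(0,1)$.
\end{theorem}

By a linear change of variables, \eqref{eq:FK} is also sharp for every ellipse $K$. The value that governs recovery can be computed.

\begin{theorem}\label{thm:half}
We have $\Lambda_1(1)=1/2$. If $K$ is the centered disk of radius $W$, then the function
\begin{equation}\label{eq:u0}
u_0(z)=\frac{\sin(2\pi W|z|)}{|z|\,(1-4W^2|z|^2)}\in PW^1_K
\end{equation}
has exactly half of its $L^1$ norm in the disk $|z|<1/(2W)$.
\end{theorem}

For a disk $K$, Logan's phenomenon therefore holds for all $\Omega$ with $|\Omega||K|<\pi^2/4$. The elementary estimate of \cite{DS89} gives the condition $|\Omega||K|<1/2$.

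We briefly describe the proof. Suppose that $\max|u|=1$ and $\Phi^{(p)}_\Omega(u)=1-\tau$, and let
\begin{equation}\label{eq:Psi}
\Psi(s)=\min(s,\tau)-\tau\min(s,1),\qquad s\ge0 .
\end{equation}
Then $\tau|\Omega|\ge\int\Psi(|u|^p)$. We bound the right-hand side separately on each line through a maximum point of $|u|$, a device familiar from multivariate Remez inequalities \cite{BG}. This leads to a nonconvex problem on $\R$ with weight $|x|$. If a minimizer is even, it can be rotated into a radial band-limited function, and the bound turns out to be sharp.

The difficulty is to prove evenness. To do so we drop the constraint $|u|\le1$ and make an interval $[0,a]$ free of charge. The relaxed problem has only one Lagrange multiplier, and its sign is known. We test minimizers with variations that move a single critical value, in the spirit of \cite{MO}, and conclude with a sign argument of Chebyshev--Markov type.

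\subsection{Sharp inequalities for band-limited operators}\label{ss:operators}

Let $\Sc^1_K$ be the space of trace class operators on $L^2(\R)$ whose Fourier--Wigner transform (spreading function) is supported in $K$. The Husimi function of $\rho$ is $H_\rho(z)=\langle\rho\,\pi(z)h_0,\pi(z)h_0\rangle$, where $\pi(z)$ is a time-frequency shift and $h_0(t)=2^{1/4}e^{-\pi t^2}$.

\begin{theorem}\label{thm:recovery}
Let $0<|\Omega|<N_K$ and $\rho\in\Sc^1_K$. Suppose that we observe $Y=H_\rho+n$, where $n\in L^1(\R^2)$ and $\|n\|_{L^1(\Omega^c)}\le\eps$. Then every minimizer $\tilde\rho$ of $\|H_{\tilde\rho}-Y\|_1$ over $\Sc^1_K$ satisfies
\[
\|H_{\tilde\rho}-H_\rho\|_1\le\frac{2\eps}{1-2\Lambda_1(|\Omega|/N_K)} .
\]
If $\eps=0$, then $\rho$ is the unique minimizer. If $K$ and $\Omega$ are disks with $|\Omega|=N_K$, then uniqueness fails for some $n$ supported in $\Omega$.
\end{theorem}

Missing data correspond to $n=-\chi_\Omega H_\rho$. The next result concerns the operator STFT $\V_\gamma\rho(z)=\gamma^*\pi(z)^*\rho$ of \cite{DLMS}, and bounds the Rayleigh quotient studied in \cite{ASS}.

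\begin{theorem}\label{thm:stft}
Let $\gamma,\rho$ be nonzero Hilbert--Schmidt operators on $L^2(\R)$ such that $\gamma\gamma^*\in\Sc^1_K$ or $\rho\rho^*\in\Sc^1_K$. If $1\le p<\infty$, $\V_\gamma\rho\in L^p(\R^2,\Sc^2)$ and $0<|\Omega|<\infty$, then
\[
\frac{\int_\Omega\|\V_\gamma\rho(z)\|_{\Sc^2}^p\,dz}{\int_{\R^2}\|\V_\gamma\rho(z)\|_{\Sc^2}^p\,dz}\le\Lambda_p\Big(\frac{|\Omega|}{4N_K}\Big).
\]
No smaller function of $|\Omega|/N_K$ has this property for all disks $K$.
\end{theorem}

In particular, for such windows the recovery certificate of \cite{ASS} holds on every set with $|\Omega|<4N_K$.

\begin{remark}
Our argument is specific to the plane. It uses that $|x|\,dx$ becomes a translation invariant measure in the variable $t=x^2$. We make no claim about functions of three or more variables, or about operators on $L^2(\R^d)$ with $d\ge2$.
\end{remark}

\section{Preliminaries}\label{s:prel}

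\subsection{Notation}
We use $\hat u(\xi)=\int u(z)e^{-2\pi iz\cdot\xi}dz$, and $D_R$ denotes the centered disk of radius $R$. The Schatten classes on $L^2(\R)$ are denoted by $\Sc^p$. Inside estimates, $c$ and $C$ stand for positive constants.

\subsection{Functions of exponential type}
We refer to \cite{Boas} for the general theory. Fix $1\le p<\infty$. Let $X$ be the space of entire functions of exponential type at most $1$ whose restrictions to $\R$ lie in $L^p(|x|\,dx)$. Let $X_1$ be the space of entire $h$ of type at most $1$ with $h/(x+i)\in L^p(|x|\,dx)$. We use the following facts.

\begin{enumerate}
\item[(E1)] Every $f\in X$ equals $f*\chi$ for a fixed Schwartz function $\chi$. Hence each derivative $f^{(k)}$, $k\ge0$, lies in $X$, tends to $0$ at $\pm\infty$, and satisfies $\sup_{|s|\le1}|f^{(k)}(\cdot+s)|\in L^p((1+|x|)dx)$.

\item[(E2)] Suppose that an entire function is a finite combination of elements of $X$ with rational functions as coefficients. It lies in $X$ if these are bounded at infinity, and in $X_1$ if they are $O(|x|)$.

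\item[(E3)] If $f\in X$, $a\ge0$ and $|f|\le1$ on $\R\setminus[0,a]$, then
\[
|f(\zeta)|\le\exp\big|\Im\sqrt{\zeta(\zeta-a)}\big|,\qquad \zeta\in\C .
\]
Indeed, the exponent is harmonic off $\R\setminus(0,a)$, vanishes on this set, and equals $|\Im \zeta|+O(1)$. So the Phragm\'en--Lindel\"of principle applies.

\item[(E4)] If $F$ is entire and $|F(t)|\le Ce^{|\Im\sqrt t|}$, then $z\mapsto F(|z|^2)$ has spectrum in $D_{1/(2\pi)}$. This follows from the Paley--Wiener--Schwartz theorem, since $|\Im\sqrt{\zeta_1^2+\zeta_2^2}|\le|\Im\zeta|$ on $\C^2$.

\item[(E5)] An entire function of type at most $2b$ that is bounded and nonnegative on $\R$ equals $|f|^2$ on $\R$ for an entire $f$ of type at most $b$ (Akhiezer's theorem, \cite[Theorem~7.5.1]{Boas}).
\end{enumerate}

\subsection{Quantum harmonic analysis}
For $z=(x,\omega)$ let $\pi(z)g(t)=e^{2\pi i\omega t}g(t-x)$, and let $\check T$ be the conjugate of $T$ by the parity operator. For $S,T\in\Sc^1$ and $u\in L^1(\R^2)$, Werner's convolutions are
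\[
S\star T(z)=\tr\big(S\pi(z)\check T\pi(z)^*\big),\qquad u\star S=\int u(z)\pi(z)S\pi(z)^*dz .
\]
They map boundedly into $L^1(\R^2)$ and $\Sc^1$ respectively, and preserve positivity. The Fourier--Wigner transform $\mathcal F_WS(z)=e^{-\pi ix\omega}\tr(\pi(-z)S)$ is injective and satisfies \cite{Werner,LS}
\begin{equation}\label{eq:conv}
\mathcal F_s(S\star T)=\mathcal F_WS\cdot\mathcal F_WT,\qquad \mathcal F_W(u\star S)=\mathcal F_su\cdot\mathcal F_WS .
\end{equation}
Here $\mathcal F_s$ is the symplectic Fourier transform. It differs from the usual one by a rotation, which does not change $N_K$. When dealing with operators we therefore define $PW^p_K$ by means of $\mathcal F_s$. For $\gamma_0=h_0\otimes h_0$ we have $\mathcal F_W\gamma_0=e^{-\pi|z|^2/2}$, and
\begin{equation}\label{eq:reps}
H_\rho=\rho\star\gamma_0,\qquad\|\V_\gamma\rho\|_{\Sc^2}^2=(\rho\rho^*)\star(\gamma\gamma^*)\check{\ } .
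\end{equation}

\section{A variational problem on the line}\label{s:line}

Fix $1\le p<\infty$ and $0<\tau<1$, and let $\Psi$ be given by \eqref{eq:Psi}. It equals $(1-\tau)s$ on $[0,\tau]$, equals $\tau(1-s)$ on $[\tau,1]$, and vanishes on $[1,\infty)$. In particular,
\begin{equation}\label{eq:Psibound}
0\le\Psi(s^p)\le p\tau(1-s),\qquad0\le s\le1 .
\end{equation}
This section is devoted to the following result.

\begin{prop}\label{prop:line}
There are $R>0$ and an entire function $F\in L^p(0,\infty)$ with the following properties.
\begin{enumerate}
\item $F>0$ on $[0,R^2]$, $|F(t)|\le e^{|\Im\sqrt t|}$ on $\C$, and
\[
\int_{R^2}^\infty|F|^p\,dt=\tau\int_0^\infty|F|^p\,dt .
\]
\item If $f\in X$ and $|f|\le|f(0)|=1$ on $\R$, then
\[
\int_\R\Psi(|f|^p)\,|x|\,dx\ge\tau R^2 .
\]
Equality implies $\{x\in\R:|f(x)|^p>\tau\}=(-R,R)$.
\end{enumerate}
\end{prop}

\subsection{The relaxed problem}
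Call a pair $(f,a)$ \emph{admissible} if $f\in X$, $a\ge0$ and $|f(a)|\ge1$. Its cost is
\[
J(f,a)=\int_{\R\setminus[0,a]}\Psi(|f|^p)\,|x|\,dx .
\]
Call it \emph{reduced} if in addition $|f|<1$ on $\R\setminus[0,a]$.

Every admissible pair can be replaced by a reduced pair of no greater cost. To see this, let $[a_-,a_+]$ be the convex hull of $\{x\in\R:|f(x)|\ge1\}$. If $a_-\ge0$, take $(f,a_+)$. If $a_-<0$, consider the function
\[
s\mapsto\int_{\R\setminus[a_-,a_+]}\Psi(|f|^p)\,|x-s|\,dx .
\]
It is affine on $[a_-,a_+]$ and is at most $J(f,a)$ at $s=0$. Hence $f(a_-+\cdot)$ or $f(a_+-\cdot)$, paired with $a_+-a_-$, has the required property.

\begin{lemma}\label{lem:exist}
The infimum of $J$ over admissible pairs is attained by a reduced pair.
\end{lemma}

\begin{proof}
Let $(f_n,a_n)$ be a reduced minimizing sequence. We may assume that $a_n$ converges in $[0,\infty]$.

Suppose that the limit is finite. By (E3), $f_n$ and $f_n'$ are uniformly bounded on $\R$. A point $x$ with $|x|>a_n+2$ and $|f_n(x)|^p=\tau$ therefore forces $J(f_n,a_n)\ge c|x|$. Since $f_n$ vanishes at infinity, it follows that $|f_n|^p<\tau$ outside a fixed interval. There $\Psi(|f_n|^p)=(1-\tau)|f_n|^p$, so $\int|f_n|^p|x|\,dx$ is bounded. Montel's theorem and Fatou's lemma give a minimizer.

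Suppose that $a_n\to\infty$. On $x>a_n$ use the variable $t=x(x-a_n)$, and set
\[
F_n(t)=f_n\Big(a_n/2+\sqrt{t+a_n^2/4}\Big),\qquad t\in\C\setminus(-\infty,-a_n^2/4].
\]
Then $|F_n(0)|=1$ and $|F_n(t)|\le e^{|\Im\sqrt t|}$. Moreover,
\[
J(f_n,a_n)\ge\int_0^\infty\Psi(|F_n|^p)\,\frac{x}{2x-a_n}\,dt ,
\]
where the last factor is at least $1/2$ and tends to $1$ for each $t$. Cauchy's estimate on disks of radius $\sqrt t/2$ gives $|F_n'(t)|\le C/\sqrt t$ for $t\ge1$. So a point $t\ge1$ with $|F_n(t)|^p=\tau$ forces $J(f_n,a_n)\ge c\sqrt t$. As before, $F_n$ is bounded in $L^p(0,\infty)$, and a subsequence converges locally uniformly to an entire function $F_\infty$. The pair $(F_\infty(x^2),0)$ is admissible. Its cost is $\int_0^\infty\Psi(|F_\infty|^p)\,dt$, so it is a minimizer by Fatou's lemma.

In both cases we finally pass to a reduced pair.
\end{proof}

From now on $(f,a)$ is an arbitrary reduced minimizer. On the real line we write
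\[
Q=\R\setminus[0,a],\qquad G=|f|^p,\qquad\ell=\Re(f'/f),\qquad E=\{x\in Q:G(x)>\tau\}.
\]
Then $G(a)=1$, $\ell(a)\le0$, and $E$ is a finite union of bounded open intervals. On $Q$ we set
\[
\sigma=1-\tau-\chi_E,\qquad\Theta=\Psi(G)\sgn x .
\]
These functions satisfy
\begin{equation}\label{eq:Theta}
\Theta=(\sigma G+\tau\chi_E)\sgn x,\qquad\Theta'=p\,\sigma G\ell\sgn x\quad\text{a.e. on }Q .
\end{equation}
We also need
\[
I(y)=\int_Q\frac{\Theta(x)}{(x-y)^2}\,dx,\qquad0\le y\le a .
\]
Since $\Theta\le0$ to the left of $0$ and $\Theta\ge0$ to the right of $a$, the function $I$ is strictly increasing. It may be infinite at an endpoint, but we only use it where it is finite.

\subsection{The first variation}

\begin{lemma}\label{lem:first}
The following statements hold.
\begin{enumerate}
\item $\int_Q\Theta\,dx=0$.
\item There is $\mu\ge0$ such that
\begin{equation}\label{eq:EL}
\int_Q\sigma G\,\Re(h/f)\,|x|\,dx=\mu\,\Re(h/f)(a),\qquad h\in X .
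\end{equation}
\item If $\ell(a)=0$, then $\ell'(a)<0$. If $\ell(a)\ne0$ or $a=0$, then $\mu=0$.
\item If $a>0$, then $\ell$ has exactly one zero $y_0$ in $(0,a]$, and $f$ does not vanish on $[y_0,a]$.
\item If $a>0$ and $G(0)=1$, then $(f(a-\cdot),a)$ is also a reduced minimizer, and $\ell(0),\ell(a)$ are not both zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $s\le a$, the pair $(f(\cdot+s),a-s)$ has cost
\[
\int_{-\infty}^s\Psi(G)(s-x)\,dx+\int_a^\infty\Psi(G)(x-s)\,dx .
\]
The derivative at $s=0$ is $-\int\Theta$, which proves the claim if $a>0$. If $a=0$ we obtain $\int\Theta\ge0$, and the minimizer $(f(-\cdot),0)$ gives the opposite inequality.

(2) We have $G\notin\{0,\tau,1\}$ almost everywhere. By dominated convergence, the derivative of $J(f+\eps h,a)$ at $\eps=0$ is $p$ times the left-hand side of \eqref{eq:EL}. This real-linear functional of $h$ is nonnegative whenever $\Re(h/f)(a)>0$, and \eqref{eq:EL} follows.

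Before continuing, we record a consequence. Let $V$ be a real rational function, bounded at infinity, with no pole except possibly at one point $y\in(0,a)\cup\{a\}$. Assume that $f(y)\ne0$ and that $V\ell$ is regular at $y$. Let $\Pi$ be the principal part of $V\Im(f'/f)$ at $y$. Then $h=Vf'-i\Pi f$ lies in $X$, and $\Re(h/f)=V\ell$. We insert this in \eqref{eq:EL} and integrate by parts, using \eqref{eq:Theta}. Since $xV\Theta$ vanishes at $0$ and at $a$, we get
\begin{equation}\label{eq:V}
\int_Q\Theta\,(xV)'\,dx=-p\mu\,(V\ell)(a).
\end{equation}

(3) Taking $V=1$ gives $\mu\ell(a)=0$. Suppose that $\ell(a)=\ell'(a)=0$. If $a>0$, define $V$ by $xV=(x-a)^{-2}-a^{-2}$. If $a=0$, then $G$ has a maximum at $0$, so $\ell''(0)=0$, and we take $V=x^{-3}$. In both cases the left-hand side of \eqref{eq:V} is $-2\int\Theta\,(x-a)^{-3}<0$. The right-hand side is nonnegative, because $V>0>\ell$ just to the right of $a$. This is a contradiction. Since $G<1$ to the right of $a$, we conclude that $\ell(a)=0$ implies $\ell'(a)<0$. If $a=0$, then $\ell(0)=0$, and $V=1/x$ gives $\mu\ell'(0)=0$. Hence $\mu=0$.

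(4) Let $y\in(0,a]$ be a zero of $\ell$, and take $V=x/(x-y)$. Then $(xV)'=1-y^2/(x-y)^2$. By (1) and \eqref{eq:V},
\begin{equation}\label{eq:Izero}
I(y)=0\quad\text{if }y<a,\qquad aI(a)=p\mu\ell'(a)\le0\quad\text{if }y=a .
\end{equation}
As $I$ is strictly increasing, there is at most one such $y$. If $\ell(a)=0$, it is $a$. Otherwise $G>1$ on an interval $(a',a)$ with $a'\ge0$ and $G(a')=1$, and Rolle's theorem provides $y_0$ in this interval.

(5) The reflected pair is admissible and reduced, and its cost is $J(f,a)-a\int\Theta=J(f,a)$. If $\ell(0)=\ell(a)=0$, then \eqref{eq:Izero} for the two minimizers gives $I(a)\le0\le I(0)$. This is impossible.
\end{proof}

By (5), after a reflection if necessary, we may assume that
\begin{equation}\label{eq:transversal}
a>0\ \text{ and }\ G(0)=1\quad\Longrightarrow\quad\ell(0)>0 .
\end{equation}

\subsection{The zeros of a minimizer}

\begin{lemma}\label{lem:zeros}
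All zeros of $f$ are real.
\end{lemma}

\begin{proof}
Suppose that $f(\zeta)=0$ with $\zeta\notin\R$, and let $r(x)=(x-a)/(x-\zeta)$. For $\eps\in\C$ the pair $((1+\eps r)f,a)$ is admissible. With $G_\eps=|1+\eps r|^pG$, formula \eqref{eq:Psi} gives, on $Q$,
\[
\Psi(G_\eps)-\Psi(G)\le\sigma(G_\eps-G)-\chi_E\,(\tau-G_\eps)_++\tau(G_\eps-1)_+ .
\]
We integrate against $|x|\,dx$ and average over the circle $|\eps|=\delta$.

The first term contributes $\frac{p^2\delta^2}4\int_Q\sigma G|r|^2|x|\,dx+O(\delta^3)$. On $\R$ we have $|r|^2=\Re(\alpha r)$, where $\alpha$ is determined by $\Re\alpha=1$ and $\Re(\alpha\bar\zeta)=a$. So the integral vanishes by \eqref{eq:EL} with $h=\alpha rf$.

For the second term, take an endpoint $b>a$ of $E$. Then $G(b)=\tau$ and $r(b)\ne0$. For $\eps$ in a fixed proportion of the circle, we have $\tau-G_\eps\ge c\delta$ on a subinterval of $E$ of length $c\delta$ adjacent to $b$. The contribution is therefore at most $-c\delta^2$.

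The third term is supported near $a$ and, if $G(0)=1$, near $0$. On $Q$ near $a$, we have $\log G\le-c(x-a)^2$ by Lemma~\ref{lem:first}(3), and $|r|\le C|x-a|$. So the term is $O(\delta^2)$ and is supported in an interval of length $O(\delta)$. If $a>0$ and $G(0)=1$, then $\log G\le-c|x|$ just to the left of $0$, by \eqref{eq:transversal}. There the term is $O(\delta)$ and is supported where $|x|=O(\delta)$. Both contributions are $O(\delta^3)$.

The average cost is thus smaller than $J(f,a)$ for small $\delta$, a contradiction.
\end{proof}

Let $z_k$ be the zeros of $f$, counted with multiplicity. By Hadamard's theorem, multiplication by a factor $e^{i(\alpha_0+\alpha_1x)}$ with $\alpha_0,\alpha_1\in\R$ makes $f$ real on $\R$ with $f(a)=1$. The new function still has type at most $1$, because its square is $f(\zeta)\overline{f(\bar\zeta)}$. We make this replacement, which does not change $G$. Then
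\begin{equation}\label{eq:Hadamard}
f(a+s)=e^{\ell(a)s}\prod_k\Big(1-\frac s{z_k-a}\Big)e^{s/(z_k-a)},\qquad\ell'(x)=-\sum_k\frac1{(x-z_k)^2}<0 .
\end{equation}
In particular, $\ell=f'/f$ is strictly decreasing between consecutive zeros of $f$.

We next divide the weight in \eqref{eq:EL} by $x$. If $a>0$, let $\nu=\mu/a$. For $h\in X_1$ with $h(0)=0$, we may apply \eqref{eq:EL} to $h/x$. Hence there is $T\in\R$ such that
\begin{equation}\label{eq:S}
\int_Q\sigma G\,\frac hf\,\sgn x\,dx-\nu h(a)+Th(0)=0,\qquad h\in X_1 .
\end{equation}
The integral converges by H\"older's inequality. If $a=0$, then $\mu=0$, and the same argument shows that the integral is a real multiple of $h(0)$. This multiple changes sign when $f$ is replaced by $f(-\cdot)$. So in this case we may assume that \eqref{eq:S} holds with $T=0$ and some $\nu\ge0$.

In both cases $\nu\ge0$ and $\nu f'(a)=0$. Taking $h=f'$ and using \eqref{eq:Theta}, we obtain
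\begin{equation}\label{eq:T}
p\,Tf'(0)=\Psi(G(0)).
\end{equation}
Together with \eqref{eq:transversal}, this shows that $T=0$ whenever $G(0)=1$. Finally,
\begin{equation}\label{eq:nu}
p\,\nu\,\ell'(a)=I(a)\qquad\text{if }\ell(a)=0 .
\end{equation}
For $a>0$ this is \eqref{eq:Izero}. For $a=0$ it follows from \eqref{eq:S} with $h=f'/x$ and an integration by parts.

\subsection{The second variation}

\begin{lemma}\label{lem:second}
If $y\in E$ and $\ell(y)=0$, then
\begin{equation}\label{eq:second}
\tau\int_\R\frac{1-\chi_E(x)\sgn(xy)}{(x-y)^2}\,dx\le\sgn(y)\Big(\frac\nu{(y-a)^2}-\frac{Tf(0)}{y^2}\Big).
\end{equation}
\end{lemma}

Note that the integrand is nonnegative and vanishes near $y$.

\begin{proof}
Choose a closed disk centered at $y$ that contains no zero of $f$ and meets $\R$ inside $E$. On this disk we extend $G$, $\sigma$, $\chi_E$, $\sgn x$ and $\Theta$ holomorphically from its diameter. Let $\Gamma$ be the contour obtained from $Q$ by passing around $y$ along a smaller concentric semicircle. Let $\mathcal L(h)$ be the left-hand side of \eqref{eq:S} with $Q$ replaced by $\Gamma$. It makes sense when $h$ has a pole at $y$, and it vanishes on $X_1$ by Cauchy's theorem.

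Let $V=x/(x-y)$. Let $\Pi$ be the principal part of $V^2f''/f$ at $y$, plus the constant that makes $\Pi(a)=0$. For small real $\eps$, put
\[
f_\eps=f+\eps Vf'+\frac{\eps^2}2\big(V^2f''-\Pi f\big)\in X .
\]
Away from a fixed small neighborhood of $y$, the map $x\mapsto x+\eps V(x)$ is close to the identity and fixes $0$. Let $\psi_\eps$ be its inverse. On $\Gamma$, Taylor's formula gives
\begin{align*}
f_\eps\circ\psi_\eps&=\Big(1-\frac{\eps^2}2\Pi\Big)f+O(\eps^3),\\
\psi_\eps\psi_\eps'&=x-\eps(xV)'+\frac{\eps^2}2(xV^2)''+O\big(\eps^3(1+|x|)\big).
\end{align*}
By (E1), the first remainder is bounded by $|\eps|^3$ times a fixed bounded function in $L^p((1+|x|)dx)$. With $a_\eps=\psi_\eps(a)\ge0$ we have $f_\eps(a_\eps)=1+O(\eps^3)$, and the pair $(f_\eps/f_\eps(a_\eps),a_\eps)$ is admissible.

On the diameter of the disk, the $p$-th power of the modulus of this competitor stays in $(\tau,1)$. The integrand of its cost is therefore holomorphic in the disk, and we may move the path of integration to $\psi_\eps(\Gamma)$. After the change of variables $\psi_\eps$, dominated convergence shows that the cost equals
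\[
J(f,a)-\eps\int_\Gamma\Theta\,(xV)'\,dx+\frac{\eps^2}2\int_\Gamma\Big(\Theta\,(xV^2)''-p\,\sigma G\,x\Pi\sgn x\Big)dx+o(\eps^2).
\]
The coefficient of $\eps$ must vanish. Since $\int_\Gamma\Theta=0$, this means that
\begin{equation}\label{eq:fp}
\int_\Gamma\frac{\Theta(x)}{(x-y)^2}\,dx=0 .
\end{equation}

The coefficient of $\eps^2$ must be nonnegative. Integration by parts shows that it equals $-\frac p2\mathcal L(h_2)$, where
\[
h_2=(xV^2)'f'+x\Pi f=(xV^2f')'-x\big(V^2f''-\Pi f\big).
\]
Here we used that $(xV^2)'(0)=0$, $\Theta(a)=0$, $h_2(0)=0$ and $\nu h_2(a)=0$. The principal part of $h_2$ at $y$ is $-y^3f''(y)/(x-y)^2$. As $f'(y)=0$, it follows that $h_2+y^3\ell'(y)f/(x-y)^2\in X_1$. Therefore
\[
0\le-\mathcal L(h_2)=y^3\ell'(y)\,\mathcal L\Big(\frac f{(x-y)^2}\Big).
\]
By \eqref{eq:Theta} and \eqref{eq:fp},
\[
\mathcal L\Big(\frac f{(x-y)^2}\Big)=-\tau\int_\Gamma\frac{\chi_E\sgn x}{(x-y)^2}\,dx-\frac\nu{(y-a)^2}+\frac{Tf(0)}{y^2}.
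\]
The integral of $(x-y)^{-2}$ along the whole indented real line is zero. So the last integral equals $\int_\R(\chi_E\sgn x-\sgn y)(x-y)^{-2}dx$. Since $\ell'(y)<0$, we obtain \eqref{eq:second}.
\end{proof}

We use this to show that no side lobe of $G$ rises above the level $\tau$.

\begin{lemma}\label{lem:interval}
There are $b_-\le0$ and $b_+>a$ such that $E=(b_-,0)\cup(a,b_+)$. Moreover, $f>0$ on $[b_-,b_+]$ and $T\ge0$.
\end{lemma}

\begin{proof}
Write $\beta=Tf(0)$. If $f(0)\ne0$, then \eqref{eq:T} reads
\begin{equation}\label{eq:beta}
p\,\beta\,\ell(0)=\Psi(G(0)).
\end{equation}
We also note that if $f(0)\ne0$ and $\ell(0)>0$, then $f>0$ on $[0,a]$. Indeed, a zero of $f$ in $(0,y_0)$ would produce a zero of $\ell$ in $(0,y_0)$, contrary to Lemma~\ref{lem:first}(4).

\emph{Step 1: $\ell$ has no zero in $E\cap(-\infty,0)$.}
Suppose that $y$ is such a zero. The left-hand side of \eqref{eq:second} is at least $\tau\int_0^\infty(x-y)^{-2}dx=\tau/|y|$, so $\beta\ge\tau|y|>0$. Hence $0<G(0)<1$, and \eqref{eq:beta} gives $\ell(0)>0$. Thus $f>0$ on $[0,a]$. Since $\ell(y)<\ell(0)$, there is a zero $-d$ of $f$ with $0<d<|y|$.

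Put $\vartheta=d\,\ell(0)$. We claim that $1-f(0)\le\vartheta$. This is clear if $\vartheta\ge1$, so let $\vartheta<1$. By \eqref{eq:Hadamard}, the function $\log(f(x)/(x+d))$ is concave on $[0,a]$, and its slope at $0$ is $-(1-\vartheta)/d$. Therefore
\[
1=f(a)\le f(0)\Big(1+\frac ad\Big)e^{-(1-\vartheta)a/d}\le\frac{f(0)}{1-\vartheta},
\]
which proves the claim. Now \eqref{eq:beta} and \eqref{eq:Psibound} give
\[
\beta\le\frac{\tau(1-f(0))}{\ell(0)}\le\tau d<\tau|y|,
\]
a contradiction.

By Rolle's theorem, it follows that $E\cap(-\infty,0)=(b_-,0)$ for some $b_-\le0$, and that $G$ is increasing on this interval.

\emph{Step 2: $f>0$ on $[0,a]$ and $T\ge0$.}
We may assume that $a>0$. Suppose that $f$ vanishes somewhere in $[0,a]$. Then either $f(0)=0$, or $f(0)\ne0$ and $\ell(0)\le0$. In the second case $G(0)<1$ by \eqref{eq:transversal}, so \eqref{eq:beta} gives $\ell(0)<0$ and $\beta<0$. In both cases $b_-=0$ and $\beta\le0$. We take $h=f$ in \eqref{eq:S} and use \eqref{eq:Theta} and $\int\Theta=0$. This gives $-\tau|E|=\nu-\beta\ge0$, which is impossible because $E$ is nonempty.

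Hence $f>0$ on $[0,a]$. Then $\ell(0)>\ell(y_0)=0$, and $T\ge0$ by \eqref{eq:T}.

\emph{Step 3: $\ell$ has no zero in $E\cap(a,\infty)$.}
Suppose that there is one, and let $y$ be the largest. Let $z^*\le\infty$ be the first zero of $f$ to the right of $y$. Then $E\subset(-\infty,z^*)$. Put
\[
d=y-a,\qquad m=1+\frac d{z^*-y}\ge1 .
\]
The ranges $x<a$ and $x>z^*$ contribute at least $\tau m/d$ to the left-hand side of \eqref{eq:second}. The set $(y,z^*)\setminus E$ contributes a positive amount. Since $\beta\ge0$, we get
\begin{equation}\label{eq:nularge}
\nu>\tau md .
\end{equation}
In particular $\nu>0$, so $\ell(a)=0$.

Let $\lambda=-\ell'(a)=\sum_k(z_k-a)^{-2}$. Since $(1-x)e^x\ge1-x^2$ for $|x|\le1$, the product in \eqref{eq:Hadamard} gives $1-|f(a+s)|\le\min(1,\lambda s^2)$ for real $s$. By \eqref{eq:nu} and \eqref{eq:Psibound},
\begin{equation}\label{eq:nusmall}
\nu\le\frac1{p\lambda}\int_{-\infty}^0\frac{\Psi(G)}{(x-a)^2}\,dx\le\frac\tau\lambda\int_0^\infty\frac{\min(1,\lambda s^2)}{s^2}\,ds=\frac{2\tau}{\sqrt\lambda}.
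\end{equation}

Now set $\eta_k=d/(z_k-a)$. By \eqref{eq:Hadamard}, the equation $\ell(y)=0$ reads
\[
\sum_{\eta_k>1}\frac{\eta_k^2}{\eta_k-1}=\sum_{\eta_k<1}\frac{\eta_k^2}{1-\eta_k}.
\]
Since $\ell(a)=\ell(y)$, the function $f$ has a zero in $(a,y)$. So the left-hand sum is nonempty, and each of its terms is at least $4$. On the right, $1/(1-\eta_k)\le m$. Hence $4\le md^2\lambda$. Then \eqref{eq:nusmall} gives $\nu\le\tau d\sqrt m\le\tau md$, contradicting \eqref{eq:nularge}.

By Rolle's theorem, $E\cap(a,\infty)$ is a single interval $(a,b_+)$. Finally, $f$ has no zero in $\overline E\cup[0,a]=[b_-,b_+]$.
\end{proof}

\subsection{Symmetry}
The last step is to fold the identity \eqref{eq:S} about the midpoint of $[b_-,b_+]$.

\begin{lemma}\label{lem:sym}
We have $f(x)=f(a-x)$ for all $x$.
\end{lemma}

\begin{proof}
Write $[b_-,b_+]=[x_0-L,x_0+L]$ and $\varphi(s)=|s|^{p-1}\sgn s$. By \eqref{eq:S}, the signed measure
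\[
d\Sigma=\chi_Q\,\sigma\,\varphi(f)\sgn x\,dx+T\delta_0-\nu\delta_a
\]
annihilates $X_1$. By Lemma~\ref{lem:interval}, $\Sigma\ge0$ on $(b_-,a)$ and $\Sigma\le0$ on $(0,b_+)$.

Let $\xi_0=\max(x_0,a-x_0)\in[0,L]$ and $U=(x_0-\xi_0,x_0+\xi_0)$. The interval $U$, which may be empty, is contained in $(0,b_+)$ or in $(b_-,a)$. So $\Sigma$ has one sign on $U$. For $\xi>\xi_0$, the densities of $\Sigma$ at $x_0+\xi$ and $x_0-\xi$ add up to
\begin{equation}\label{eq:fold}
\big(\chi_{\{\xi>L\}}-\tau\big)\big(\varphi(f(x_0+\xi))-\varphi(f(x_0-\xi))\big).
\end{equation}
Define the entire function $B$ by $f(x_0+\xi)-f(x_0-\xi)=\xi B(\xi^2)$. Since $\varphi$ is nondecreasing, \eqref{eq:fold} is either zero or has the sign of $B(\xi^2)/(\xi^2-L^2)$.

Suppose that $B\not\equiv0$. Let $q$ be the monic polynomial formed from the zeros of $B$ in $[0,\xi_0^2)$, with multiplicity. For $k\in\{1,2\}$, consider
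\[
Z(t)=\frac{(t-\xi_0^2)^k\,B(t)}{(t-L^2)\,q(t)},\qquad h(x)=Z\big((x-x_0)^2\big).
\]
We claim that $k$ can be chosen so that $Z$ is entire, $Z(\xi_0^2)=0$, and $h\,d\Sigma\ge0$ on $U$.
\begin{itemize}
\item If $B(L^2)=0$, the first two properties hold for both values of $k$. The function $Z$ has no zero in $[0,\xi_0^2)$, and the choice of $k$ determines its sign there.
\item If $B(L^2)\ne0$, then $f(b_-)\ne f(b_+)=\tau^{1/p}$. This forces $b_-=0$ and $f(0)<f(b_+)$. Hence $\xi_0=L$, $U=(0,b_+)$ and $B(L^2)>0$. With $k=2$, the function $Z=(t-L^2)B/q$ is negative on $[0,L^2)$, as required.
\end{itemize}
By (E2), $h\in X_1$, so $\int h\,d\Sigma=0$. The contribution of $U$ to this integral is nonnegative, and that of the points $x_0\pm\xi_0$ is zero. The product of $Z(\xi^2)$ with \eqref{eq:fold} is nonnegative for $\xi>\xi_0$. All contributions therefore vanish. It follows that $\Sigma=0$ on $U$, and that
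\begin{equation}\label{eq:phi}
\varphi(f(x_0+\xi))=\varphi(f(x_0-\xi))\qquad\text{for a.e. }\xi>L .
\end{equation}
If $p>1$, this contradicts $B\not\equiv0$.

Let $p=1$. Since $\Sigma=0$ on $U$, we have $U\ne(0,b_+)$. So $b_-<0$ and $f(b_-)=f(b_+)$. The zeros of $f$ are simple. Indeed, for a multiple zero $z_k$, the function
\[
\frac{x(x-b_-)(x-b_+)}{(x-z_k)^2}\,f(x)\in X_1
\]
would have a strictly positive integral against $\Sigma$. By \eqref{eq:phi}, the zeros are then symmetric about $x_0$. So $f(x_0+\xi)=e^{\alpha\xi}f(x_0-\xi)$ for some $\alpha\in\R$. Taking $\xi=L$ gives $\alpha=0$, again a contradiction.

Thus $f$ is symmetric about $x_0$. Since $G(2x_0-a)=1$, we have $2x_0-a\ge0$. By symmetry, $G<1$ on $(-\infty,2x_0-a)$, and
\[
0=\int_Q\Theta\,dx=\int_0^{2x_0-a}\Psi(G)\,dx .
\]
The last integrand is positive, so $2x_0=a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:line}]
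By Lemma~\ref{lem:sym}, $f(x)=F(x(x-a))$ for an entire function $F$, and $|F(t)|\le e^{|\Im\sqrt t|}$ by (E3). The map $t=x(x-a)$ sends the measure $|x|\,dx$ on $Q$ to Lebesgue measure on $(0,\infty)$. It sends $E$ to $(0,R^2)$, where $R^2=b_+(b_+-a)$, and $F>0$ on $[0,R^2]$.

If $a>0$, then $y_0=a/2$, so $\ell(a)\ne0$. Hence $\mu=0$ in all cases, by Lemma~\ref{lem:first}(3). Equation \eqref{eq:EL} with $h=f$ gives $\int_Q\sigma G|x|\,dx=0$, which is the identity in (1). It also gives
\begin{equation}\label{eq:value}
\min J=\int_Q(\sigma G+\tau\chi_E)\,|x|\,dx=\tau R^2 .
\end{equation}

If $f$ is as in (2), then $(f,0)$ is admissible, and the inequality follows. In case of equality, $(f,0)$ is a minimizer. It is reduced, since otherwise the reduction would discard an interval of positive cost. The analysis above applies to every reduced minimizer, so $\{|f|^p>\tau\}$ is a centered interval. By \eqref{eq:value}, its half-length is $R$.
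\end{proof}

\section{Proofs of Theorems~\ref{thm:FK} and \ref{thm:half}}\label{s:plane}

The following form of the inequality covers both functions and the operator STFT.

\begin{prop}\label{prop:plane}
Let $v\in L^p(\R^2)$ be nonzero, nonnegative, continuous and vanishing at infinity. Assume that, on every line of direction $\theta$, the function $v$ is the modulus of an entire function of type at most $\pi w_K(\theta)$. Let $0<|\Omega|<\infty$, put $\tau=1-\Phi^{(p)}_\Omega(v)$, and let $R$ be as in Proposition~\ref{prop:line}. Then
\begin{equation}\label{eq:area}
|\Omega|\ge\frac{R^2}{\pi^2}\,N_K\qquad\text{and}\qquad\Phi^{(p)}_\Omega(v)\le\Lambda_p\big(|\Omega|/N_K\big).
\end{equation}
If the first inequality is strict, so is the second.
\end{prop}

\begin{proof}
After a translation and multiplication by a constant, $v\le v(0)=1$. On each line through $0$ the zeros of $v$ are isolated, so $0<\tau<1$. We have
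\begin{equation}\label{eq:upper}
\int_{\R^2}\Psi(v^p)\,dz\le\tau|\Omega|+\int_{\Omega^c}v^p\,dz-\tau\int_{\R^2}v^p\,dz=\tau|\Omega| .
\end{equation}
For almost every $\theta$ we can write $v(r\cos\theta,r\sin\theta)=|f_\theta(\pi w_K(\theta)r)|$ with $f_\theta\in X$. Polar coordinates and Proposition~\ref{prop:line}(2) give
\begin{equation}\label{eq:lower}
\int_{\R^2}\Psi(v^p)\,dz=\int_0^\pi\frac1{\pi^2w_K(\theta)^2}\int_\R\Psi(|f_\theta|^p)\,|x|\,dx\,d\theta\ge\frac{\tau R^2}{\pi^2}\,N_K .
\end{equation}
This proves the first inequality.

The disk $D=D_{1/(2\pi)}$ has $N_D=\pi^3$. So the centered disk $D'$ with $|D'|/N_D=|\Omega|/N_K$ contains $D_R$. By (E4) and Proposition~\ref{prop:line}(1), the function $F(|z|^2)$ lies in $PW^p_D$ and has concentration $1-\tau$ on $D_R$. Its concentration on $D'$ is at least $1-\tau$, and is strictly larger if $D'\ne D_R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FK}]
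A function $u\in PW^p_K$ is continuous and vanishes at infinity. Its restriction to a line of direction $\theta$ has spectrum in an interval of length $w_K(\theta)$. After a modulation, this restriction has type at most $\pi w_K(\theta)$. Proposition~\ref{prop:plane} with $v=|u|$ proves \eqref{eq:FK}.

The unit ball of $PW^p_D$ is compact for locally uniform convergence, so the supremum defining $\Lambda_p(s)$ is attained. A maximizer is nonzero almost everywhere. Hence $0<\Lambda_p<1$ and $\Lambda_p$ is strictly increasing.

Finally, let $K$ be a disk and suppose that equality holds in \eqref{eq:FK}. By scaling and modulation we may take $K=D_{1/(2\pi)}$, and we normalize $v=|u|$ as above. Then \eqref{eq:upper} and \eqref{eq:lower} are both equalities. The first shows that $\Omega=\{v^p>\tau\}$ up to a null set, since the level set $\{v^p=\tau\}$ is null. By the second and Proposition~\ref{prop:line}(2), the set $\{v^p>\tau\}$ meets almost every line through $0$ in $(-R,R)$. So $\Omega=D_R$ up to a null set.
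\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Let $p=1$. By scaling we may take $W=1/(2\pi)$. We use the classical fact that the square wave is a high-pass signal (see \cite{Logan}). If $f\in X$ is even, then $xf(x)$ is integrable and of type at most $1$. It is therefore orthogonal to $\sin jx$ for every integer $j\ge1$. The Fourier series of $\sgn\sin x$ converges boundedly, so
\begin{equation}\label{eq:square}
\int_0^\infty f(r)\sgn(\sin r)\,r\,dr=0 .
\end{equation}

For $f(r)=\sin r/\big(r(1-r^2/\pi^2)\big)$, the product $f\sgn\sin r$ equals $|f|$ for $r<\pi$ and $-|f|$ for $r>\pi$. Together with (E4), this shows that $u_0\in PW^1_K$ and $\Phi^{(1)}_{D_\pi}(u_0)=1/2$. Hence $\Lambda_1(1)\ge1/2$.

Now let $R$ and $F$ correspond to $\tau=1/2$, and put $f(r)=F(r^2)$. Suppose that $R<\pi$. Then $f\sgn\sin r=|f|>0$ on $(0,R+\delta)$ for some $\delta>0$, and so
\[
\int_0^\infty f(r)\sgn(\sin r)\,r\,dr>\int_0^R|f|\,r\,dr-\int_R^\infty|f|\,r\,dr=0 .
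\]
This contradicts \eqref{eq:square}, so $R\ge\pi$. If $\Lambda_1(1)>1/2$, then some $u\in PW^1_K$ would have concentration exactly $1/2$ on a disk of radius less than $\pi$. This is excluded by the first inequality in \eqref{eq:area}.
\end{proof}

\section{Concentration estimates for the operator STFT}\label{s:stft}

\begin{proof}[Proof of Theorem~\ref{thm:stft}]
Let $v=\|\V_\gamma\rho\|_{\Sc^2}$. By \eqref{eq:conv} and \eqref{eq:reps}, the function $v^2$ is integrable and has spectrum in $K$ or in $-K$. Since it is real, its spectrum lies in $K\cap(-K)$. On a line of direction $\theta$, it is therefore a bounded nonnegative function of type at most $\pi w_K(\theta)$. By (E5), $v$ satisfies the assumptions of Proposition~\ref{prop:plane} with $\frac12K$ in place of $K$. As $N_{K/2}=4N_K$, the inequality follows.

For sharpness, let $u\neq0$ be a Schwartz function with spectrum in $D_{1/2}$, and let $D'$ be a centered disk. For $0<W\le1$, take
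\[
K=D_W,\qquad\Omega=W^{-1}D',\qquad\gamma=\gamma_0,\qquad\rho=\big(|u(W\cdot)|^2\star\gamma_0\big)^{1/2}.
\]
Then $\rho\rho^*\in\Sc^1_K$ and $|\Omega|/(4N_K)=|D'|/N_{D_{1/2}}$. By \eqref{eq:conv},
\[
\|\V_\gamma\rho(\cdot/W)\|_{\Sc^2}^2=|u|^2*\big(W^{-2}e^{-\pi|\cdot|^2/W^2}\big).
\]
As $W\to0$, the right-hand side tends to $|u|^2$ pointwise, and it decays rapidly, uniformly in $W$. The Rayleigh quotient therefore tends to $\Phi^{(p)}_{D'}(u)$. Such functions $u$ are dense in $PW^p_{D_{1/2}}$, so the bound cannot be lowered.
\end{proof}

\begin{remark}
Let $S\in\Sc^1_K$ be a density operator. Taking $p=2$, $\gamma=S^{1/2}$ and $\rho$ of rank one gives the bound
\[
\|\chi_\Omega\star S\|_{\mathrm{op}}\le\Lambda_2\big(|\Omega|/(4N_K)\big)
\]
for the mixed-state localization operator with window $S$.
\end{remark}

\section{Operator recovery from phase space measurements}\label{s:recovery}

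The passage from concentration to recovery is the argument of Logan, Donoho and Stark \cite{Logan,DS89,DL}, as used in \cite[Section~7]{ASS}.

\begin{proof}[Proof of Theorem~\ref{thm:recovery}]
By \eqref{eq:conv} and \eqref{eq:reps}, the map $\rho\mapsto H_\rho$ is a bijection from $\Sc^1_K$ onto $PW^1_K$. Its inverse is
\begin{equation}\label{eq:inverse}
u\mapsto(u*\chi)\star\gamma_0,
\end{equation}
where $\chi$ is a Schwartz function with $\mathcal F_s\chi=e^{\pi|z|^2}$ on $K$.

Let $\delta=\Lambda_1(|\Omega|/N_K)$. By Theorems~\ref{thm:FK} and \ref{thm:half}, $\delta<1/2$. For every $u\in PW^1_K$,
\begin{align*}
\|u-n\|_1&\ge\|n\|_{L^1(\Omega)}-\|u\|_{L^1(\Omega)}+\|u\|_{L^1(\Omega^c)}-\|n\|_{L^1(\Omega^c)}\\
&\ge\|n\|_1-2\eps+(1-2\delta)\|u\|_1 .
\end{align*}
If $\tilde\rho$ is a minimizer, then $u=H_{\tilde\rho}-H_\rho$ satisfies $\|u-n\|_1\le\|n\|_1$. This gives the error bound. If $\eps=0$, the same estimate shows that every $u\ne0$ has a strictly larger residual than $u=0$. So $\rho$ is the unique minimizer.

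Now let $K$ and $\Omega$ be disks with $|\Omega|=N_K$. A translate and modulation $u$ of the function \eqref{eq:u0} lies in $PW^1_K$ and has half of its norm on $\Omega$. Take $n=\chi_\Omega u$. The estimate above, with $\delta=1/2$ and $\eps=0$, shows that $\rho$ is a minimizer. Since $\|u-n\|_1=\|n\|_1$, the operator with Husimi function $H_\rho+u$ is a second one.
\end{proof}

\begin{remark}
By \eqref{eq:inverse}, we have $\|\tilde\rho-\rho\|_{\Sc^1}\le\|\chi\|_1\|H_{\tilde\rho}-H_\rho\|_1$. Recovery is therefore also stable in trace norm, with an additional constant that depends only on $K$.
\end{remark}

\end{document}
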